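# Loose Legendrian knots without a common overtwisted disk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dymara proved that two Legendrian knots with the same classical invariants are Legendrian isotopic if they avoid a common overtwisted disk. We show that on every closed oriented 3-manifold, for all but finitely many overtwisted contact structures, it is enough that each knot avoids some overtwisted disk. More precisely, outside a finite set of contact structures, any two overtwisted disks are contact isotopic. This was previously known only on S³ and for certain structures with non-torsion Euler class.

## 1. Introduction

Throughout, M is a closed, connected, oriented 3-manifold. Contact structures are positive and cooriented. A Legendrian knot is *loose* if its complement is overtwisted.

### Previous results

Dymara [Dy, Theorem 4.1] proved the following. Let ξ be trivial as a plane bundle, and let K and L be Legendrian knots **in the complement of one overtwisted disk**. Suppose that

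- (a) the knot type of K contains infinitely many framed isotopy classes;
- (b) K and L are isotopic as framed knots;
- (c) K and L have the same rotation number for some trivialization of ξ.

Then K and L are Legendrian isotopic.

The topological hypotheses were weakened by Ding–Geiges [DG] and Cahn–Chernov [CC]. The general form is an h-principle [CE, Theorem 2.2], credited to Dymara and Eliashberg–Fraser [EF]:

> Two formally Legendrian isotopic knots in the complement of a common overtwisted disk are Legendrian isotopic.

A *formal Legendrian isotopy* is a smooth isotopy of knots together with a deformation of their tangent vectors into ξ, through nonzero vectors and constant on the two given knots. Parametric versions are in [CP, FF]. All these theorems require the common disk.

Two loose knots need not avoid a common disk [Dy]. The hypothesis can be dropped if any two overtwisted disks are contact isotopic. To my knowledge, this has been established for closed manifolds in only two cases (compare [FFPS, Remark 1.4]).

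1. **The sphere** (Chekanov, Vogel [V]). It holds for every overtwisted structure on S³ except one, denoted ξ₋₁. In ξ₋₁ it fails, and there are formally isotopic loose knots that are not Legendrian isotopic.
2. **Strongly overtwisted structures** (Fernández [Fe]). It holds, together with a full parametric h-principle, if |⟨e(ξ),[S]⟩| > max(0, −χ(S)) for some closed connected oriented surface S ⊂ M.

The second case requires a non-torsion Euler class. It therefore includes no structure on a rational homology sphere, and none of the structures in Dymara's theorem.

### New results

**Theorem A.** *For every M there is a finite set 𝓔(M) of homotopy classes of plane fields with the following property. If ξ is overtwisted and [ξ] ∉ 𝓔(M), then any two overtwisted disks in (M,ξ) are contact isotopic.*

Each homotopy class contains exactly one overtwisted structure up to isotopy [E1]. So only finitely many overtwisted structures are excluded, whereas every M carries infinitely many that are trivial as plane bundles.

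**Theorem B.** *If [ξ] ∉ 𝓔(M), then two loose Legendrian knots in (M,ξ) are Legendrian isotopic if and only if they are formally Legendrian isotopic. If ξ is moreover trivial as a plane bundle, any two loose knots satisfying (a)–(c) are Legendrian isotopic.*

**Theorem C.** *If ξ is overtwisted and [ξ] ∉ 𝓔(M), then the inclusion of the space of contact structures on M into the space of plane fields induces an isomorphism of fundamental groups based at ξ.*

The example ξ₋₁ shows that an exceptional set is unavoidable in general. We do not determine the smallest possible 𝓔(M).

### Method

We move two given overtwisted disks off a Legendrian spine of a Heegaard handlebody. We then destabilize the spine and show, by an induction in the style of Newman's diamond lemma, that all choices lead to the same class of overtwisted disks. The induction can fail only at a position with a bounded number of visible destabilizations. We prove that such positions occur in only finitely many homotopy classes. This last step follows the strategy of the Colin–Giroux–Honda finiteness theorem for tight structures [CGH]: find a normal form, and compare normal forms by Lutz twists.

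## 2. Tools

### Overtwisted disks

An *overtwisted disk* is a contact embedding of the germ of (ℝ³, ker(cos r dz + r sin r dθ)) along {z = 0, r ≤ π}. We often identify it with its image. Every overtwisted open set contains one, and each has disjoint parallel copies arbitrarily nearby.

We use two theorems.

**(E)** (Eliashberg [E1].) Let A be a nonempty finite union of disjoint overtwisted disks in (M,ξ). The inclusion of the contact structures equal to ξ near A into the plane fields equal to ξ near A is a weak homotopy equivalence.

**(V)** (Chekanov, Vogel [V].) In an overtwisted structure on S³ not isotopic to ξ₋₁, any two overtwisted disks are contact isotopic.

Call two overtwisted disks *equivalent* if they are joined by a finite chain of overtwisted disks in which consecutive members are disjoint. The next lemma is known; see [FF].

**Lemma 2.1.** *Two overtwisted disks that are disjoint from a third are contact isotopic, and the path traced by the centre can be prescribed up to homotopy. Consequently, overtwisted disks are equivalent if and only if they are contact isotopic.*

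*Proof.* Let D₀ and D₁ be disjoint from E. Choose a smooth isotopy φ_t, supported away from E, such that φ₁ carries the germ D₀ to the germ D₁. Choose it so that the centre x of D₀ follows the prescribed homotopy class and dφ_t(ξ_x) = ξ.

The path φ_t\*ξ is constant near E and at x, and its endpoints agree near D₀. Since D₀ contracts to x, the path is homotopic, rel endpoints and rel E, to a path of plane fields constant near D₀. By (E) for E ∪ D₀, the new path η_t can be taken to be contact. By (E) for E, it is homotopic to φ_t\*ξ through paths of contact structures.

Gray's theorem gives an isotopy ψ_t, fixed near D₀, with ψ_t\*ξ = η_t. Its parametric version deforms the path φ_tψ_t⁻¹, rel endpoints, to a contact isotopy. This proves the first assertion.

Two disjoint disks both miss a parallel copy of one of them, so equivalent disks are contact isotopic. Conversely, in a contact isotopy D_t, a parallel copy of D_s misses D_t for all t near s. ∎

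**Lemma 2.2.** *Let B be an overtwisted ball whose boundary is convex with connected dividing set. Cap it with a tight ball to obtain (S³,η). If η is not isotopic to ξ₋₁, then all overtwisted disks in int B are equivalent within int B.*

*Proof.* By (V), two such disks are joined by a chain in S³. Some small ball in the cap misses the chain. A contact isotopy supported near the cap shrinks the cap into that ball. Apply its inverse to the chain. ∎

### Convex surfaces

An *attaching arc* on a convex surface is an arc that meets the dividing set transversally in its two endpoints and in one interior point. We use the following standard facts [G1, G2, H1, H2].

**(C1)** A convex surface can be moved through convex surfaces to realize any characteristic foliation divided by its dividing set. A motion through convex surfaces changes the adjacent regions only by contact isotopy and invariant collars. Overtwisted disks and bypasses can therefore be carried along, also when the attaching arc moves through attaching arcs. Tightness of a compact manifold is unaffected by deformations that keep the boundary convex, and by adding a collar whose levels are all convex.

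**(C2)** Every collar of a convex sphere with disconnected dividing set is overtwisted. A handlebody built from Darboux balls and contact 1-handles is tight. Up to isotopy it carries no other tight structure with the same boundary foliation ([E2], after cutting along the cocores).

**(C3)** Along a trivial attaching arc, a bypass exists in every collar, and attaching it gives an invariant layer. This bypass is unique up to contact isotopy [FF, Theorem 3.1]. Any bypass layer, seen from its other side, is again a bypass layer.

**(C4)** (Discretization [Co, H2]; see [FFPS, §2.3].) In any contact 3-manifold, two convex surfaces that are smoothly isotopic rel their Legendrian boundary are joined by a finite sequence of convex surfaces in which consecutive ones cobound a single bypass layer.

A *model cylinder* is D² × [z₀,z₁] with the contact form cos z dx − sin z dy. It is a standard neighbourhood of a Legendrian arc, so it serves as the middle of a contact 1-handle. Its side is ruled by vertical Legendrian segments, and the dividing set there is a double helix. Attaching a bypass from outside along a vertical attaching arc removes one full turn of the helix (the twist number lemma of [H1]).

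**Lemma 2.3.** *Let S be a convex surface with dividing set Γ. Let V ⊂ S consist of disjoint annuli, foliated by circles that meet Γ, and of rectangles foliated by intervals. Rectangles may be attached to the annuli along leaves. Suppose that the leaves are transverse to Γ, that V contains a standard collar of ∂S, and that every component of S ∖ V meets Γ. Then, after moving S through convex surfaces, all leaves of V are Legendrian.*

*Proof.* An invariant form λ + u dt is contact when u dλ + λ∧du > 0. Fix u with zero set Γ.

On V take λ = b ds, where s is a local coordinate constant on leaves. The contact condition says that (b,u) turns monotonically along each leaf. It can be solved on the annuli and then, being linear in λ, on the rectangles by interpolation. Extend λ to S with λ∧du > 0 along Γ. The condition now holds near V ∪ Γ.

Away from Γ the condition reads d(λ/u) > 0. Each component U of S ∖ (V ∪ Γ) is adjacent to an arc of Γ, so ∫_U d(λ/u) = +∞. Hence there is a compactly supported 1-form κ on U with d(λ/u) + dκ > 0. Replace λ by λ + uκ and apply (C1). ∎

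## 3. Attaching arcs on a sphere

Let B be a contact ball whose boundary is convex with connected dividing set Γ. Label the three points of an attaching arc p on Γ so that the chord p₁p₂ lies in R₊ and the chord p₂p₃ lies in R₋.

There are two types of attaching arc. They are mirror images of each other and are distinguished by the cyclic order of p₁, p₂, p₃. For one type, a bypass attached from inside B is trivial, and a bypass attached from outside produces three dividing curves. We call this type *positive*. For *negative* arcs the roles of the two sides are exchanged.

Orient Γ so that (p₁,p₂,p₃) is in cyclic order exactly when p is positive. Write (x,y) for the open arc of Γ from x to y.

Suppose that Γ is a double helix on an annulus in ∂B. If the helix has the handedness of the model cylinder, its vertical attaching arcs are negative, because an outside bypass leaves Γ connected. For the opposite handedness they are positive.

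If p and q are disjoint attaching arcs, we say that q *interleaves* p when its three points lie in three different components of Γ ∖ p.

**Lemma 3.1.** *Let p be positive and let q be disjoint from p.*

1. *If q interleaves p, the cyclic order is p₁, q₃, p₂, q₁, p₃, q₂. In particular p interleaves q.*
2. *Otherwise q keeps its sign when the bypass along p is dug out of B.*

*Proof.* (1) The chord q₁q₂ cannot cross p₁p₂, so neither of its ends lies in (p₁,p₂). Likewise neither end of q₂q₃ lies in (p₂,p₃). This determines the order.

(2) The bypass reconnects the three arcs of Γ ∖ p into one curve and keeps their orientations. Two points of q lie on the same arc, so the cyclic order of its three points is unchanged. ∎

Now let ρ ⊂ ∂B be an embedded arc transverse to Γ. A *triple* of ρ is an attaching arc contained in ρ.

**Lemma 3.2.**

1. *Let x₁,…,x_m be consecutive points of ρ ∩ Γ, all of whose triples are negative. For 3 ≤ i ≤ m−2, the neighbours of x_i on Γ among these points are x_{i−2} and x_{i+2}.*
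2. *Let r and r′ be successive positive triples of ρ. Let q be a positive arc disjoint from the segment of ρ that they span, and suppose that r interleaves q. If r′ follows r in the direction from r₁ to r₃, then two points of r′ lie in (q₁,q₂). In the other direction, two points of r′ lie in (q₂,q₃). In both cases r′ does not interleave q.*

*Proof.* Shift indices so that x_ix_{i+1} ⊂ R₊ for odd i. Let I_i be the closed arc of Γ running from the odd-indexed to the even-indexed point of {x_i, x_{i+1}}. By the sign convention, the triple x_ix_{i+1}x_{i+2} is negative exactly when I_{i+1} ⊂ I_i.

In (1) the arcs I_i are therefore nested. The odd points advance along Γ and the even points retreat, which gives the claim.

For (2), write r = x₁x₂x₃ with x_i = r_i. The cyclic order is x₁, q₃, x₂, q₁, x₃, q₂. The chord x₃x₄ cannot cross q₁q₂, so x₃ and x₄ both lie in (q₁,q₂). If x₂x₃x₄ is positive, we are done. Otherwise I₃ ⊂ I₂, which forces I₃ ⊂ (q₁,q₂). The arcs I_i keep shrinking until r′ is reached, so the first chord of r′ has both ends in (q₁,q₂).

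The other direction follows by exchanging R₊ with R₋ and reversing the orientation of Γ. ∎

## 4. States and cores

Fix a Heegaard splitting M = N ∪_Σ H of genus g ≥ 1. Write N as a 0-handle with g one-handles D² × [0,1]. The annuli ∂D² × [0,1] ⊂ Σ are the *tubes*.

Fix curves γ₁,…,γ_g ⊂ Σ bounding disks that cut H into a ball, and put γ = ⋃γ_j. Arrange that γ crosses the tubes in vertical segments, called *sides*, that each γ_j crosses a tube, and that each tube is crossed. The sides cut the tubes into *strips*. In each strip fix one vertical segment, its *rail*.

Let Γ₀ ⊂ Σ be the dividing set of a structure on N built from a Darboux ball and model cylinders, each with at least one full turn. After an isotopy outside the tubes, Γ₀ is transverse to γ and meets every component of Σ ∖ (γ ∪ tubes). For n ∈ ℤ^g with all n_e ≥ 0, obtain Γ_n by adding n_e full turns to the helix in tube e.

**States.** A *state* of (M,ξ) consists of such an n and an embedding ι: N → M, isotopic to the inclusion, for which ι(N) is tight and has convex boundary with dividing set ι(Γ_n). We consider states up to isotopy through states.

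When working with one state, we pull ξ back by a diffeomorphism isotopic to the identity, so that ι is the inclusion. By Lemma 2.3 we may assume that the vertical segments of the tubes, and the curves parallel to γ near γ, are Legendrian.

**Destabilizations.** Suppose n_e ≥ 1, and let Δ ⊂ H be a bypass along a triple of a rail in tube e. We call Δ *destabilizing*. Attaching it to N removes one turn from tube e.

The result is tight. Indeed, N is obtained by adding contact 1-handles to a ball that contains the relevant part of the tube. On that ball the triple is negative, hence trivial from outside. So we obtain a new state, a *destabilization*, in which n_e has dropped by one.

**Cut systems.** A *cut system* consists of disjoint convex disks F_j ⊂ H with ∂F_j = γ_j and with standard collars. We call these disks *faces*. Remove invariant neighbourhoods W_j = F_j × [0,1] from H and round the edges. This leaves a ball B with convex boundary, and ∂B contains the rails.

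**Cores.** A *core* of the cut system is either B itself or a ball obtained from B by digging out one bypass. The attaching arc a of that bypass must be a triple of a rail, or must lie in the interior of a copy of a face in ∂B.

If a is a triple, we delete from its tube a horizontal piece of at most three turns containing a. The tubes, strips, sides and rails *of the core* are what remains. A *triple of a core* is a triple of one of its rails. It has a sign whenever the dividing set on the boundary of the core is connected.

**Proposition 4.1.** *Fix Q. The contact structures on M that admit a state, a cut system, and a tight core with at most Q positive triples lie in a finite set 𝓕_Q of homotopy classes of plane fields.*

The contact structures here are not assumed to be tight. We prove the proposition in Section 7.

## 5. Proof of Theorem A

### The exceptional set

Two triples are *distant* if they lie in different tubes or are separated by a horizontal circle of a tube. A positive triple is *useful* if it lies on a handle with n_e ≥ 2. A *link* is the segment of a rail spanned by two successive useful triples, which we call its *ends*.

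Three numbers are bounded in terms of the fixed Heegaard data:

- the number of positive triples that are not useful;
- the number of triples not distant from a given triple;
- the number of links meeting a given triple or link.

We can therefore fix Q so large that the following holds.

> (∗) In a core with more than Q positive triples, given any two triples p and q, there are three links that are disjoint from each other and from p and q. The ends of each link are distant from p, from q, and from the ends of the other two links.

Let 𝓔(M) consist of 𝓕_Q and the connected sums of its members with ξ₋₁. This is a finite set. Fix an overtwisted ξ with [ξ] ∉ 𝓔(M).

For a state ι, consider the overtwisted disks that lie in the complement of some state obtained from ι by zero or more destabilizations. Let Ω(ι) be the set of their equivalence classes in (M,ξ).

**Proposition 5.1.** *For every state ι, the set Ω(ι) has exactly one element.*

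*Proof.* We use induction on Σn_e. The argument also covers the case n = 0, in which there are no destabilizations.

For a destabilizing bypass Δ, let ω(Δ) be the unique element of Ω of the destabilized state. By (C1), Ω(ι) consists of the classes ω(Δ) and the classes of overtwisted disks in int H. The induction hypothesis gives two rules.

- **(R1)** An overtwisted disk in int H that is disjoint from Δ has class ω(Δ).
- **(R2)** Let Δ and Δ′ be disjoint destabilizing bypasses along distant triples, at least one of which is on a handle with n_e ≥ 2. Then ω(Δ) = ω(Δ′), because attaching both gives a common destabilization.

**Step 1. For any cut system, all overtwisted disks in int B are equivalent.**

Let D and D′ be two of them. If the dividing set of ∂B is disconnected, a thin collar contains an overtwisted disk disjoint from both. So assume that it is connected.

If B has more than Q positive triples, one of them is useful. By (C3) it has a bypass in a collar that misses D and D′. Apply (R1).

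Otherwise, replace ξ on B by the tight structure with the same boundary. The resulting structure ζ lies in 𝓕_Q, and ξ is the connected sum of ζ with the capped-off ball (S³,η). Since [ξ] ∉ 𝓔(M), the structure η is not ξ₋₁. Apply Lemma 2.2.

For an overtwisted core B′ ⊂ B, we can now define ω(B′) to be the class of its overtwisted disks.

**Step 2. In a tight core B′, all bypasses along useful triples have the same value of ω.**

Since [ξ] ∉ 𝓕_Q, the core has more than Q positive triples. By (C3), each useful triple has a bypass in B′, unique up to contact isotopy.

Form a graph whose vertices are the useful triples. Join two of them if they are distant and do not interleave. By Lemma 3.1(2), adjacent triples have disjoint bypasses, so by (R2) they have the same value of ω. It remains to show that the graph is connected.

Suppose that p and q lie in different components, and choose three links by (∗). Distant triples in different components interleave, so each end of a link interleaves p or q. By Lemma 3.2(2), the two ends cannot interleave the same one. Hence each link has

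- an end r that interleaves q and is adjacent to p, and
- an end r′ that interleaves p and is adjacent to q.

For two of the three links, say (r,r′) and (s,s′), the primed end follows the unprimed end in the same direction in the sense of Lemma 3.2(2). By symmetry, assume that this is the direction from the first point to the third.

The triples r and s′ are distant and lie in different components, so they interleave. By Lemma 3.2(2), two points of r′ lie in (s′₁,s′₂).

Both r′ and s′ interleave p. By Lemma 3.1(1), their first points lie in (p₂,p₃), their second points in (p₃,p₁), and their third points in (p₁,p₂). Thus r′₃ ∉ (s′₁,s′₂), and so r′₁ ∈ (s′₁,s′₂). This means that r′₁ comes after s′₁ in the arc (p₂,p₃).

Exchanging the two links shows that s′₁ comes after r′₁. This is a contradiction, so the graph is connected.

For a tight core B′, let ω(B′) be the common value.

**Step 3. For every core B′ of B, we have ω(B′) = ω(B).**

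This is clear if B′ is overtwisted. If B is tight, a bypass along a useful triple of B′ is also a bypass in B. Its triple is positive for B, by tightness, so again the claim holds.

Suppose that B′ is tight and B is overtwisted. Then B is obtained from B′ by attaching a bypass from outside along an arc q that misses the rails of B′. This bypass is not trivial, so q is positive.

By Lemma 3.2(2), one end r of any link does not interleave q. Dig the bypass Δ along r out of B′. By Lemma 3.1(2), q is still positive. Attaching the outside bypass along q therefore produces a sphere with three dividing curves. So B contains an overtwisted disk disjoint from Δ, and (R1) gives ω(B) = ω(Δ) = ω(B′).

**Step 4. The class ω(B) does not depend on the cut system.**

Since H is a handlebody, two cut systems are smoothly isotopic rel boundary. Break the isotopy into moves of one face at a time, and apply (C4). This reduces us to two systems that differ in one face, where the old and new faces cobound a bypass layer. Removing that layer gives a ball that is a core of both systems. Apply Step 3.

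Write ω for this class.

**Step 5. Ω(ι) = {ω}.**

By construction ω ∈ Ω(ι). Any overtwisted disk in int H misses some cut system: move the faces off it by a smooth isotopy, and then perturb them to be convex. So its class is ω.

In the same way, any destabilizing bypass Δ misses some cut system. Digging it out gives a core B′. If B′ is overtwisted, then ω(Δ) = ω(B′) by (R1). If B′ is tight, then ω(Δ) = ω(B′) by (R2), applied to Δ and a bypass along a useful triple of B′. In both cases ω(Δ) = ω. ∎

### End of the proof

Let D and D′ be overtwisted disks in (M,ξ). Realize a spine of N, up to isotopy, by a Darboux ball that misses D ∪ D′ and by g Legendrian arcs that miss D.

Each arc is smoothly isotopic rel ends, in the complement of the rest of the spine, to a Legendrian arc that misses D′. By the Fuchs–Tabachnikov theorem ([FT]; for long knots in any contact manifold, [Dy, Lemma 4.6]), smoothly isotopic Legendrian arcs become Legendrian isotopic after stabilizations. The stabilizations can be made arbitrarily small.

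Treat the arcs in turn. Each time, extend the Legendrian isotopy to a contact isotopy that fixes the rest of the spine, and move D′ by its inverse. We obtain a spine that misses both D and a contact isotopic copy of D′.

After further stabilizations, a standard neighbourhood of this spine is a state. By Proposition 5.1 the two disks in its complement are equivalent. Lemma 2.1 now gives Theorem A, subject to Proposition 4.1. ∎

## 6. Twisting

Let T be a two-sided surface transverse to a Legendrian vector field v. The flow of v gives a neighbourhood T × [0,1] with v = ∂_z. There the contact structure is the kernel of a family α_z of nowhere zero 1-forms on T, and the contact condition says that α_z turns monotonically.

Choose a conformal structure on T, and rotate α_z further in the same sense, by an angle that increases from 0 to 2π. We call this *twisting along T*. It is the Lutz modification used in [CGH].

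**Lemma 6.1.**

1. *Twisting along a closed surface preserves the homotopy class of the plane field.*
2. *Let S be a convex surface to which v is tangent near T. Then S remains convex after twisting. Its dividing set gains two points on each v-segment in S ∩ (T × [0,1]) and is unchanged elsewhere.*

*Proof.* (1) Let α and α′ be the old and new forms. Let f(z) ≥ 0 be supported in (0,1) and positive wherever they differ. The forms (1−t)α + tα′ + t(1−t)f(z)dz vanish nowhere.

(2) In the notation of Lemma 2.3, the characteristic foliation is given by b ds, and (b,u) turns monotonically along each segment. Twisting replaces b by a function b′ that has two more zeros, all simple, and equals b near the ends.

On each segment choose u′, equal to u near the ends, so that (b′,u′) turns monotonically. The condition is linear in u′, so the choices can be patched by a partition of unity in s. The total turning has increased by 2π, so u′ has two more zeros than u. ∎

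**Lemma 6.2.** *Let Y be a tight ball with convex boundary, or the handlebody of a state. Let V ⊂ ∂Y be ruled by Legendrian intervals transverse to the dividing set. Let c₁,…,c_k ⊂ V be disjoint curves transverse to the ruling; in the handlebody case, assume that they are meridians of the tubes.*

*Suppose that each c_i has a neighbourhood which, with its orientation, ruling and dividing set, is the side of a model cylinder, with c_i horizontal. Let C be obtained from ⋃c_i by an isotopy along the ruling.*

*Then C bounds disjoint disks in Y that are transverse to a Legendrian line field extending the ruling. Twisting along any number of parallel copies of these disks leaves Y tight.*

*Proof.* First let C = ⋃c_i. Each c_i meets the dividing set twice and bounds a disk. Hence Y has a second structure with the same dividing set, built from Darboux balls and contact 1-handles, in which the c_i bound horizontal disks of model cylinders. By hypothesis we can make the two rulings agree near the c_i.

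In invariant collars, write the given structure as λ + u dt and the second as λ′ + u dt, rescaling so that u is the same. Attach to the second structure a long collar in which λ′ is slowly replaced by λ through linear interpolation. The collar is contact and its levels are convex. By (C1) and (C2), the result is the given structure on Y.

Both λ and λ′ vanish on the ruling near c_i. So the ruling extends across the collar, and the horizontal disks extend by the annuli c_i × interval. Twisting along these disks lengthens the model cylinders, which remain contact 1-handles. By Lemma 6.1(2), it keeps the levels of the collar convex. The twisted structure is therefore tight.

For general C, extend the line field to a Legendrian line field near the union of V and the disks. Extend the isotopy to one of Y that moves points along this line field. The disks stay transverse to the line field. The corresponding twisted structures form a family with convex boundary, so all of them are tight by (C1). ∎

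## 7. Proof of Proposition 4.1

In this section, "bounded" means bounded in terms of Q and the fixed Heegaard data. Let ζ have a tight core B′ with at most Q positive triples. Let Γ be the dividing curve of ∂B′, which is connected. Tubes, strips, sides and rails are those of the core.

Divide the points of Γ on each rail into at most Q+1 intervals that contain no positive triple. Call these intervals *runs*. The number of runs is bounded, and Lemma 3.2(1) applies to each of them.

### Step 1. Bands

No face has a closed dividing curve, because at least one copy of each face survives unchanged in ∂B′. So the dividing set of each face is a chord diagram.

Consider a chord that joins two consecutive endpoints. With boundedly many exceptions, it ends on a side, away from the ends of that side, and misses the arc a. It then extends to an arc of Γ joining two consecutive points of an adjacent rail. By Lemma 3.2(1), this can happen only within two places of the end of a run.

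So there are boundedly many such chords. The dual tree of each chord diagram thus has boundedly many leaves, and the chords fall into boundedly many parallel families.

Subdivide these families and discard boundedly many chords, so that each remaining family misses a and has each of its two ends along a single side. Then discard the first and last chord of each family. What remains of a family is covered by a rectangle, which we call a *band*, ruled by intervals transverse to the chords.

Apply Lemma 2.3 to each face, using its boundary collar, its bands, and a small rectangle around a if a lies there. The discarded chords guarantee the hypothesis of the lemma. We may thus assume that the rulings of the bands are Legendrian, and we extend them invariantly across the W_j.

Near γ, use the standard edge-rounding model of [H1], which is fibred by Legendrian curves parallel to γ. We take the bypass layer, if there is one, to be a small neighbourhood of its half-disk.

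Let V ⊂ ∂B′ be the union of

- the two copies of each band, and
- the strips, widened to include the adjacent rounded edges and face collars.

Then V is ruled by Legendrian intervals transverse to Γ. It is a fibred neighbourhood of a train track. In particular, a closed multicurve in V transverse to the ruling is determined, up to isotopy along the ruling, by its *weights*: the numbers of times it passes through the band copies.

Let w be the vector that records the number of chords in each band copy.

### Step 2. Spirals

We claim that V contains boundedly many disjoint annuli A_i with the following properties. On each A_i, the curve Γ is a double helix with the handedness of the model cylinder. The core c_i of A_i is transverse to the ruling and has bounded weight vector [c_i]. Finally,

  **(7.1)**  w = Σ 2k_i [c_i] + w₀,

where the k_i are nonnegative integers and w₀ is bounded.

The rail points cut Γ into *steps*. Call a step *regular* if it and its two neighbouring strands on each side run parallel through V, through one band copy, from a single run to a single run. By Step 1, all but boundedly many steps are regular. Hence there are boundedly many maximal arcs of Γ made of regular steps. Call them *threads*.

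A thread with more steps than there are runs visits some run twice. Take a shortest subarc J of the thread with both ends on one run. Its length is bounded. Its ends are neighbours on Γ among the points of that run, so by Lemma 3.2(1) they are of the form x_i and x_{i+2}.

The curve Γ crosses the rail in the same direction at x_i and x_{i+2}. Since the steps of J are regular, the continuation of Γ beyond x_{i+2} runs parallel to J and arrives at x_{i+4}. Repeating this in both directions shows that the whole thread is a spiral, which advances by two strands in each period.

The strand between two successive turns also consists of regular steps. It belongs to a second thread, which meets the run at points of the other parity. The relation between the two threads is symmetric, and their lengths differ by a bounded amount.

So the long threads come in pairs. Apart from boundedly many steps, each pair is a double helix in an annulus A_i swept out by the ruling segments between its adjacent strands. Annuli from different pairs are disjoint, because these segments meet no other strands. The triples of a run are negative, so by Section 3 the helix has the handedness of the model cylinder.

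Let k_i be the number of turns in A_i. Only boundedly many steps are not accounted for by these turns. This proves (7.1).

### Step 3. Comparison

The *type* of the configuration consists of the following data, up to isotopy:

- the part of Σ outside the tubes, with its dividing arcs and their signs;
- the arrangement of the bands and the discarded chords in each face, relative to the sides;
- the position of a;
- the vectors [c_i] and w₀.

There are finitely many types. The type and the numbers k_i determine w. They therefore determine the chord diagrams and, by counting endpoints along sides, the number of turns in every tube.

These data determine ζ up to isotopy, by (C1) and (C2). Indeed, N and B′ are tight, the W_j are invariant, and the bypass layer is determined by a.

Suppose that infinitely many homotopy classes occur. Choose one configuration for each. Pass to a subsequence in which the type is constant and each k_i is nondecreasing and of constant parity. We obtain non-homotopic structures ζ and ζ′ of the same type, with k′_i − k_i = 2d_i ≥ 0. By (7.1),

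  w′ − w = 4m, where m = Σ d_i [c_i].

The two copies of a band b have the same number of chords, so m has the same value m_b on both.

Each extra turn in a tube adds two endpoints to each of its sides. So the sum of the m_b over the band ends on a side of tube e is a number m_e that does not depend on the side. Moreover, ζ′ has exactly 2m_e more turns than ζ in that tube.

We now build a closed surface T₀ in (M,ζ).

1. In tube e take m_e disjoint meridians transverse to the ruling. Span them by disks in N, using Lemma 6.2.
2. In each band b take m_b disjoint arcs transverse to the ruling. Continue them through the face collar, still transverse to the ruling, to end on the meridians. The numbers match along every side. Take the products of these arcs with [0,1] in the W_j, and extend across the rounded edges.
3. The surface built so far meets ∂B′ in a multicurve C ⊂ V, transverse to the ruling, with weight vector m. So C is isotopic along the ruling to the union of d_i parallel copies of each c_i. Cap it with disks in B′, using Lemma 6.2.

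The Legendrian line fields transverse to these pieces agree on Σ and ∂B′, where they are given by the rulings. After a small smoothing, T₀ is a closed surface transverse to a Legendrian line field that is tangent to Σ and ∂B′ and invariant on the W_j. The surface misses the bypass layer.

Let T be the boundary of a thin neighbourhood of T₀ fibred by this line field. It is two-sided. Twist ζ along T to obtain ζ″.

By Lemma 6.2, both N and B′ are tight for ζ″. The structure on each W_j is still invariant, and the bypass layer is unchanged. By Lemma 6.1(2), band b has gained 4m_b chords and tube e has gained 2m_e turns.

Thus ζ″ has the same dividing sets and attaching arc as ζ′, and so it is isotopic to ζ′. But ζ″ is homotopic to ζ by Lemma 6.1(1). This contradicts the choice of ζ and ζ′.

Proposition 4.1 follows, and the proof of Theorem A is complete. ∎

## 8. Proofs of Theorems B and C

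**Proof of Theorem B.** Let K and L miss overtwisted disks D and D′ respectively. By Theorem A, a contact isotopy carries D′ to D. It carries L to a Legendrian isotopic knot that misses D. Now apply the h-principle quoted in the introduction or, for the second statement, Dymara's theorem. Conversely, every Legendrian isotopy is a formal one. ∎

**Proof of Theorem C.** Let X be the space of pairs consisting of a contact structure on M and an overtwisted disk for it. Let X′ be the space of pairs consisting of a plane field and a positive frame at a point of M whose first two vectors form an oriented basis of the plane. Taking the derivative at the centre of the disk defines a map X → X′.

The space X fibres over the space of germs of orientation-preserving embeddings along the model disk, which is weakly equivalent to the oriented frame bundle of M. The space X′ fibres over that frame bundle. On fibres, the map is a weak equivalence by (E) and the contractibility of the disk. Hence X → X′ is a weak equivalence.

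By Gray's theorem, X also fibres over the space of contact structures. Its fibre Z over ξ is the space of overtwisted disks, which is connected by Theorem A. Likewise X′ fibres over the space of plane fields, and its fibre Z′ over ξ is homotopy equivalent to the unit circle bundle of ξ.

The map π₁Z → π₁Z′ is onto. Rotating the model disk gives the class of the circle fibre, and Lemma 2.1 lifts every element of π₁M.

The two fundamental groups in the theorem are the cokernels of π₁Z → π₁X and π₁Z′ → π₁X′. The map between them is therefore an isomorphism. ∎
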